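\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}

\title{Heat Traces and Noncommutative Geometry of Conformal Nets}
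\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L87, 46L80, 19K35, 81T05, 81T40}

\begin{document}

\begin{abstract}
We associate a $\theta$-summable spectral triple with every irreducible finite-index sector of every conformal net. The JLO cocycles separate the sectors, and fusion is a Kasparov product. This removes all three hypotheses from a theorem of Carpi and Hillier: complete rationality, supersymmetry and the trace-class condition. The main step is to show that the heat trace of a sector is at most its statistical dimension times the vacuum heat trace. This bound is attained in the high temperature limit, which proves the Kac--Wakimoto formula for all conformal nets. For completely rational nets we also prove Cardy's formula, with its exact constant.
\end{abstract}

\maketitle

\section{Introduction}

In \emph{noncommutative geometry} a space is replaced by a spectral triple, consisting of an algebra, a representation and a Dirac operator $D$. If $e^{-tD^2}$ is trace class for all $t>0$, the triple is called $\theta$-summable. It then has a Chern character, the JLO cocycle, which pairs with K-theory. The small $t$ behaviour of $\tr e^{-tD^2}$ carries metric information. For example, on a compact manifold the heat trace of a vector bundle divided by the scalar heat trace tends to the rank.

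\emph{Conformal nets} are the operator algebraic form of chiral conformal field theory (CFT). Their finite-index representations $\lambda$ generate a fusion ring, and each has a statistical dimension $d(\lambda)$ and a conformal Hamiltonian $L_0^\lambda$. Building on \cite{CCH,CCHW}, Carpi and Hillier described the fusion ring by spectral triples and KK-theory. They treated loop groups first \cite[Thms.~4.6, 4.8]{CH} and then general nets \cite[Thm.~5.7, Rem.~5.8]{CH}. Their general theorem has three hypotheses. The net must be completely rational, it must admit a superconformal tensor product, and $e^{-\beta L_0^\lambda}$ must be trace class in every irreducible sector. The last property was conjectured for completely rational nets, see \cite[Sect.~5.1]{CH} and \cite{Kaw}, and for all conformal nets in \cite[Sect.~7]{MTW}.

Part of this has been settled since. Complete rationality and the expected fusion rules hold for all loop group nets \cite{Ten,Gui2}, and by the recent preprint \cite{OAI} for the net of any simple unitary strongly rational vertex operator algebra. For such nets the heat traces are governed by Zhu's modular invariance theorem \cite{Zhu}. For an arbitrary conformal net, Henriques and Tener \cite{HT} have proved the trace-class condition in the vacuum sector. As far as we know it has remained open in the other sectors, even under complete rationality.

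In this paper we remove all three hypotheses (Theorem~\ref{th:main}) and determine the behaviour of the heat traces. Put $Z_\lambda(\beta)=\tr e^{-\beta L_0^\lambda}$, and write $Z_0$ for the vacuum. For every conformal net, of central charge $c$, and every $\lambda$ of finite index we prove
\begin{equation}\label{eq:intro1}
Z_\lambda(\beta)\le d(\lambda)Z_0(\beta),\qquad
\lim_{\beta\to0}\frac{Z_\lambda(\beta)}{Z_0(\beta)}=d(\lambda),
\end{equation}
and $Z_0(\beta)=O(e^{\pi^2c/6\beta})$ as $\beta\to0$. So the constant $d(\lambda)$ is optimal for every net and every sector. If the net is completely rational, with global index $\mu$, we obtain
\begin{equation}\label{eq:intro2}
Z_\lambda(\beta)\sim \frac{d(\lambda)}{\sqrt\mu}\,e^{\pi^2c/6\beta},\qquad\beta\to0 .
\end{equation}
The limit in \eqref{eq:intro1} is the Kac--Wakimoto formula. Longo proved a local analogue of it \cite{Lo97}. Kawahigashi and Longo \cite{KL} obtained the formula itself, and \eqref{eq:intro2}, assuming that the characters are modular. We do not assume modularity.

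The supersymmetry hypothesis had to be removed rather than verified. We show that it fails for every nontrivial net without currents, including the Virasoro and moonshine nets, for which it is asserted in \cite[Sect.~5.2]{CH}. Where it holds, our triples are those of \cite{CH} with a degenerate summand discarded.

The proofs start from the vacuum theorem of \cite{HT} and from the fact that $e^{-\beta L_0}$ is completely positive for the natural cone of a local algebra. This fact is close to the $L^2$-nuclearity identity of Buchholz, D'Antoni and Longo \cite{BDL}, which Xu \cite{Xu} has combined with \cite{HT} to bound mutual information. The inequality in \eqref{eq:intro1} is modelled on the domination of semigroups on vector bundles \cite{HSU}. Our thermodynamic limit argument uses the idea of Longo's holomorphic dimension \cite{Lo01}, and \eqref{eq:intro2} relies on \cite{CLTW,LX}. Sectors of infinite index, which are part of the conjecture in \cite{MTW}, are not covered, and we do not prove modularity of the characters.

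The paper is organized as follows. Section~\ref{sec:cp} contains three lemmas on standard forms. Section~\ref{sec:bounds} recalls what we need about conformal nets and proves the upper bounds. Section~\ref{sec:limit} treats the limit $\beta\to0$. In Section~\ref{sec:JLO} we construct the spectral triples and prove the main theorem. Section~\ref{sec:models} discusses superconformal tensor products and examples.

\section{Complete positivity in a standard form}\label{sec:cp}

Let $M\subset B(\H)$ be a von Neumann algebra with cyclic and separating vector $\Omega$, modular conjugation $J$ and natural cone $\cP$, see \cite{Tak}. Let $\cP_n\subset \mathrm{M}_n(\H)$ be the natural cone of $\mathrm{M}_n(M)$. It is self-dual and contains the matrices $[a_iJa_jJ\eta]$ with $a_i\in M$, $\eta\in\cP$. For any cyclic and separating $\xi\in\cP$, it is the closure of $\{[\Delta_\xi^{1/4}x_{ij}\xi]:[x_{ij}]\ge0\}$.

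We call $A\in B(\H)$ \emph{completely positive} if, acting entrywise, it preserves every $\cP_n$. Such operators commute with $J$. They form a convex cone, closed under products and weak limits, which contains $aJaJ$ for $a\in M$. Moreover $A$ is completely positive whenever
\begin{equation}\label{eq:cp}
A\Delta_\xi^{1/4}x\xi=\Delta_\xi^{1/4}\Psi(x)\xi,\qquad x\in M,
\end{equation}
for a completely positive map $\Psi:M\to M$.

\begin{lemma}\label{lem:trace}
If $A,B$ are completely positive and Hilbert--Schmidt, then $\tr(A^*B)\ge0$.
\end{lemma}

\begin{proof}
Identify $\H\otimes\H$ with the Hilbert--Schmidt operators by $\eta\otimes\zeta\mapsto|\eta\rangle\langle J\zeta|$. The natural cone of $M\bar\otimes M'$ is the closure of the vectors $y(J\otimes J)y(\Omega\otimes\Omega)$ with $y=\sum_i a_i\otimes Jb_iJ$ and $a_i,b_i\in M$. Such a vector corresponds to $Y=\sum_{i,j}|a_iJa_jJ\Omega\rangle\langle b_iJb_jJ\Omega|$, and
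\[
\tr(Y^*A)=\sum_{i,j}\langle a_iJa_jJ\Omega,\,A\,b_iJb_jJ\Omega\rangle\ge0 .
\]
By self-duality $A$ lies in this cone. So does $B$, and hence $\tr(A^*B)\ge0$.
\end{proof}

The next inequality is of a type familiar from reflection positivity \cite{KLS} and Dirichlet forms \cite{DL}.

\begin{lemma}\label{lem:KLS}
Let $H\ge0$ be self-adjoint with $e^{-tH}$ completely positive for all $t>0$, and put $\cE(\eta)=\|H^{1/2}\eta\|^2\in[0,\infty]$. For every $\psi\in\H$ there are $\psi_l,\psi_r\in\cP$ inducing the same functionals as $\psi$ on $M$ and on $M'$ respectively, such that $\cE(\psi_l)+\cE(\psi_r)\le2\cE(\psi)$.
\end{lemma}

\begin{proof}
Take the polar decomposition $\psi=v\psi_r$, with $\psi_r\in\cP$ and $v\in M$ a partial isometry such that $v^*v\psi_r=\psi_r$. Put $\psi_l=vJvJ\psi_r$. These vectors induce the required functionals. With $a_1=v$, $a_2=\pm1$ we see that
\[
X_\pm=\begin{pmatrix}\psi_l&\pm\psi\\ \pm J\psi&\psi_r\end{pmatrix}\in\cP_2 .
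\]
Hence $\langle X_-,e^{-tH}X_+\rangle\ge0$, that is,
\[
\langle\psi_l,e^{-tH}\psi_l\rangle+\langle\psi_r,e^{-tH}\psi_r\rangle\ge2\langle\psi,e^{-tH}\psi\rangle.
\]
Subtract both sides from $\|\psi_l\|^2+\|\psi_r\|^2=2\|\psi\|^2$, divide by $t$ and let $t\to0$.
\end{proof}

From now on $I=\{e^{i\theta}:0<\theta<\pi\}$.

\begin{lemma}\label{lem:mob}
Let $U$ be a positive-energy representation on $\H$ of the universal cover of $\mathrm{PSL}(2,\R)$, fixing a cyclic and separating vector $\xi\in\cP$. Suppose that $U(g)MU(g)^*\subset M$ for all $g$ near the identity with $gI\subset I$. Then its conformal Hamiltonian $L_0$ generates a completely positive semigroup $e^{-tL_0}$.
\end{lemma}

\begin{proof}
Let $P_\pm\ge0$ be the generators of the flows of $(1\pm\cos\theta)\partial_\theta$. For $a\ge0$, the map $\Ad e^{\pm iaP_\pm}$ sends $M$ into itself. Borchers' theorem \cite{Bor} therefore gives, with $\Delta=\Delta_\xi$,
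\[
\Delta^{is}e^{\pm iaP_\pm}x\xi=\exp(\pm ie^{\mp2\pi s}aP_\pm)\Delta^{is}x\xi,\qquad x\in M .
\]
Both sides continue analytically to $s=-i/4$, where we get
\[
\Delta^{1/4}\Ad e^{\pm iaP_\pm}(x)\,\xi=e^{-aP_\pm}\Delta^{1/4}x\xi.
\]
By \eqref{eq:cp}, $e^{-aP_\pm}$ is completely positive. Since $P_++P_-$ is essentially self-adjoint with closure $2L_0$, Trotter's formula concludes the proof.
\end{proof}

\section{Conformal nets, sectors and heat traces}\label{sec:bounds}

Let $\A$ be a conformal net as in \cite[Sect.~3]{CH}: irreducible, local and diffeomorphism covariant, on a Hilbert space $\H$ with vacuum vector $\Omega$ and vacuum state $\omega$. We exclude the trivial net, so $c>0$. We apply Section~\ref{sec:cp} to $M=\A(I)$ and write $r$ for the reflection $\theta\mapsto-\theta$. The following facts are known.

\smallskip
\noindent(F1) \emph{Covariance} \cite{Car,Wei,Hen,Gui1}. The projective representation of diffeomorphisms defines a unitary representation $U$ of a central extension of the universal cover of $\mathrm{Diff}(S^1)$. Every locally normal representation $\lambda$ of $\A$ carries a unitary representation $U_\lambda$ of this group, with $U_\lambda(g)=\lambda(U(g))$ for $g$ supported in an interval. It extends the canonical positive-energy M\"obius representation, and intertwiners of $\A$ intertwine it.

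\smallskip
\noindent(F2) \emph{Stress tensor} \cite{Car,CKLW,FH,Wei}. For $\lambda$ of finite index, the flow of $f\partial_\theta$ is generated by $T^\lambda(f)=\sum_n\hat f_nL_n^\lambda$. This operator is essentially self-adjoint on the smooth vectors of $L_0^\lambda$, is relatively bounded by $L_0^\lambda$, and is bounded below if $f\ge0$. If $f$ is supported in an interval $K$, the vacuum operator $T(f)$ is affiliated with $\A(K)$ and $T^\lambda(f)=\lambda(T(f))$. Finally $J\A(K)J=\A(rK)$ and $JT(f)J=T(f\circ r)$.

\smallskip
\noindent(F3) \emph{Finite index} \cite{GL,LR}. The finite-index representations form a rigid C*-tensor category with a unitary braiding, and $d$ is additive and multiplicative. Each of them can be localized inside any interval $K$. It then gives an endomorphism $\rho$ of $\A(K)$ with a faithful normal standard left inverse $\Phi$, and $d(\rho)^2\rho\circ\Phi-\id$ is completely positive (Pimsner--Popa inequality). An element of $\A(K)$ intertwining two such endomorphisms intertwines the corresponding representations of $\A$.

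\smallskip
\noindent(F4) \emph{Vacuum trace class} \cite[Thm.~B]{HT}. $Z_0(\beta)<\infty$ for all $\beta>0$.

\smallskip
By Lemma~\ref{lem:mob}, the vacuum semigroup $e^{-tL_0}$ is completely positive.

\begin{theorem}\label{th:dom}
For every finite-index representation $\rho$ and every $\beta>0$ we have $Z_\rho(\beta)\le d(\rho)Z_0(\beta)<\infty$.
\end{theorem}

\begin{proof}
Localize $\rho$ in an interval $K$ with $\overline K\subset I$, and put $d=d(\rho)$. The representation $\sigma=\Ad J\circ\rho\circ\Ad J$ is localized in $rK$. By (F2), $L_0^\sigma=JL_0^\rho J$, so $Z_\sigma=Z_\rho$. The product $\vartheta=\rho\sigma$ acts on $\H$. It agrees with $\rho$ on intervals disjoint from $rK$ and with $\sigma$ on intervals disjoint from $K$. We first prove
\begin{equation}\label{eq:theta}
Z_\vartheta(\beta)\le d^2Z_0(\beta).
\end{equation}

Let $\xi\in\cP$ represent the faithful state $\omega\circ\Phi$ of $M$. Define an isometry $R$ by $Rx\Omega=\rho(x)\xi$, $x\in M$. The conditional expectation $\rho\circ\Phi$ preserves $\omega\circ\Phi$. By Takesaki's theorem, $RJ=JR$, and the projection $e=RR^*$ commutes with $\Delta_\xi$ and satisfies $ex\xi=\rho(\Phi(x))\xi$. Hence $d^2e-1$ is completely positive, by (F3) and \eqref{eq:cp}.

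The operator $R$ intertwines the vacuum representation with $\vartheta$ on $M$. Since it commutes with $J$, it also does so on $M'=\A(I')$. Choose a unitary $W$ such that $\Ad W\circ\vartheta$ is localized inside $I$. Then $WR\in M$, and by (F3) it is an intertwiner of the whole net. Thus $R$ is one too. So $\xi=R\Omega$ is M\"obius invariant under $U_\vartheta$, and $e^{-tL_0^\vartheta}R=Re^{-tL_0}$.

A M\"obius transformation $g$ near the identity factors as $g_1g_2g_3g_4$, with $g_1$ supported in $I$, $g_2$ in $I'$, and $g_3,g_4$ in intervals disjoint from $K\cup rK$. With $V_k=U(g_k)$, (F1) gives
\[
U_\vartheta(g)=\big(\rho(V_1)V_1^*\big)\big(\sigma(V_2)V_2^*\big)U(g).
\]
The first factor is in $M$ and the second in $M'$. So Lemma~\ref{lem:mob} applies, and $S=e^{-\beta L_0^\vartheta/2}$ is completely positive.

For $s>0$ put $P_s=e^{-sL_0}$. By (F4), the completely positive operators $SP_s$ and $(d^2e-1)SP_s$ are Hilbert--Schmidt. Lemma~\ref{lem:trace} yields
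\[
\tr(P_sS^2P_s)\le d^2\tr(P_sSeSP_s)\le d^2\tr(SeS)=d^2Z_0(\beta).
\]
Letting $s\to0$ gives \eqref{eq:theta}, by lower semicontinuity of the trace.

Now apply \eqref{eq:theta} to the direct sum of $\rho$ and $n$ copies of the vacuum, which has dimension $n+d$. The resulting product contains $n^2$ copies of the vacuum and $n$ copies of each of $\rho$ and $\sigma$. Hence $n^2Z_0+2nZ_\rho\le(n+d)^2Z_0$. Cancel $n^2Z_0$, divide by $2n$ and let $n\to\infty$.
\end{proof}

Let $E_\lambda(\beta)=-\frac{d}{d\beta}\log Z_\lambda(\beta)$ be the mean energy of the Gibbs state.

\begin{theorem}\label{th:energy}
For all $\beta>0$,
\[
E_0(\beta)\le\frac c{24}+\frac{\pi^2c}{6\beta^2}.
\]
Consequently $Z_0(\beta)=O(e^{\pi^2c/6\beta})$ as $\beta\to0$.
\end{theorem}

\begin{proof}
Let $\omega_\beta$ be the Gibbs state of $L_0$, and let $f$ be real and supported in $I$. Put $a_s=(e^{isT(f)}-1)/is\in M$. Lemma~\ref{lem:trace} gives $\omega_\beta(a_sJa_sJ)\ge0$. We expand the trace in an eigenbasis of $L_0$ and let $s\to0$. Dominated convergence applies by (F2) and (F4), so
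\begin{equation}\label{eq:RP}
\omega_\beta\big(T(f)T(f\circ r)\big)\ge0 .
\end{equation}

Put $\epsilon=E_0(\beta)-c/24$ and $w=2\pi/\beta$. Cyclicity of the trace gives $\omega_\beta(L_{-n}L_n)=e^{-\beta n}\omega_\beta(L_nL_{-n})$. With the Virasoro relations it follows that, for $n\ne0$,
\[
\omega_\beta(L_nL_{-n})=b(n),\qquad b(p):=\frac{2\epsilon p+cp^3/12}{1-e^{-\beta p}} .
\]
The function $b$ is smooth, of polynomial growth. By residues, its Fourier transform $\int b(p)e^{-ip\theta}dp$ equals $\sum_{k\ge1}\gamma_ke^{-kw|\theta|}$ for $\theta\ne0$, where
\[
\gamma_k=\tfrac c{12}w^4k^3-2\epsilon w^2k .
\]
By Poisson summation, the distribution $G(\theta)=\sum_n\omega_\beta(L_nL_{-n})e^{-in\theta}$ is given on $(0,2\pi)$ by
\[
G(\theta)=\mathrm{const}+\sum_{k\ge1}\gamma_k\,\frac{e^{-kw\theta}+e^{-kw(2\pi-\theta)}}{1-e^{-2\pi kw}} .
\]
Now \eqref{eq:RP} says that $\iint f(\theta)f(\theta')G(\theta+\theta')\,d\theta\,d\theta'\ge0$ for all real $f\in C_c^\infty(0,\pi)$. By Widder's theorem \cite[Ch.~VI]{Wid}, $G$ is the two-sided Laplace transform of a positive measure. Uniqueness of Laplace transforms gives $\gamma_1\ge0$, that is, $\epsilon\le cw^2/24$. This is the first claim, and the second follows by integration.
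\end{proof}

We also need a local energy bound. For bounds of a similar kind on smeared primary fields, see \cite{CTW}.

\begin{proposition}\label{prop:local}
Let $K,\tilde K$ be intervals with $\overline K\subset\tilde K$. There are a smooth $h\ge0$ supported in $\tilde K$, a constant $C$ with $T(h)+C\ge1$, and a compact operator $Q$, such that
\[
\|x(T(h)+C)^{-1/2}\|\le\|xQ\|,\qquad x\in\A(K).
\]
\end{proposition}

\begin{proof}
By M\"obius covariance we may take $K=I$. Choose $0\le h\le1$ equal to $1$ near $\overline I$, and put $g=1-h$. Then $T(g)$ is bounded below and affiliated with $M'$. Let $q_g$ be its closed form and $\cE$ that of $L_0$. As $1-g-g\circ r\ge0$, (F2) gives
\[
q_g(\eta)+q_{g\circ r}(\eta)\le\cE(\eta)+C_0\|\eta\|^2
\]
for smooth $\eta$. By lower semicontinuity this holds whenever $\cE(\eta)<\infty$.

Let $\psi$ be a smooth unit vector, with $\psi_l,\psi_r$ as in Lemma~\ref{lem:KLS}. Since $J\psi_r=\psi_r$, we have $q_{g\circ r}(\psi_r)=q_g(\psi_r)=q_g(\psi)$. Therefore
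\[
\cE(\psi_l)\le2\cE(\psi)-\cE(\psi_r)\le2\cE(\psi)-2q_g(\psi)+C_0=2\langle\psi,T(h)\psi\rangle+C_0 .
\]
Put $Q=\sqrt2(1+L_0)^{-1/2}$, which is compact by (F4). For $x\in M$ and a suitable $C$,
\[
\|x\psi\|^2=\|x\psi_l\|^2\le\tfrac12\|xQ\|^2\big(1+\cE(\psi_l)\big)\le\|xQ\|^2\langle\psi,(T(h)+C)\psi\rangle .
\]
The smooth vectors form a core for $T(h)$, so the claim follows.
\end{proof}

\section{The high temperature limit and the statistical dimension}\label{sec:limit}

We regard the limit $\beta\to0$ as a thermodynamic limit, at temperature $1$, on circles of length $L=2\pi/\beta$. Throughout this section $L$ and $\beta$ are related in this way, and all representations of $\A$ have finite index.

Identify $\R$ with $S^1\setminus\{-1\}$. Let $\fA$ be the union of the algebras $\A(K)$ over bounded intervals $K\subset\R$, and let $\alpha_t$ be the translations. For $h\in C_c^\infty(\R)$, let $\Theta(h)$ be the stress tensor of the vector field $h\partial_x$.

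If $\overline K\subset(-L/2,L/2)$, choose a diffeomorphism $\gamma$ of $S^1$ equal to $x\mapsto e^{i\beta x}$ near $\overline K$. Put $\iota_L=\Ad U(\gamma)$ on $\A(K)$. This does not depend on $\gamma$, and it turns translations into rotations as long as $K$ stays inside $(-L/2,L/2)$. For $x\in\fA$ and large $L$ define
\[
\varphi_{\lambda,L}(x)=\frac{\tr\big(\lambda(\iota_Lx)\,e^{-\beta L_0^\lambda}\big)}{Z_0(\beta)} .
\]
By Theorem~\ref{th:dom}, $\varphi_{\lambda,L}(1)\le d(\lambda)$. The Schwarzian transformation law \cite{FH} reads $\iota_L(\Theta(h))=\beta T(h_L)-\frac{\pi c}{12L^2}\int h$, where $h_L(\theta)=h(\theta/\beta)$. Hence
\begin{equation}\label{eq:density}
\varphi_{\lambda,L}(\Theta(h))=\frac{Z_\lambda(\beta)}{Z_0(\beta)}\,\frac{\beta^2}{2\pi}\Big(E_\lambda(\beta)-\frac c{24}\Big)\int h .
\end{equation}

\begin{lemma}\label{lem:normal}
For every $\lambda$ and every bounded $K$ there is a compact operator $Q$ such that $\varphi_{\lambda,L}(x^*x)\le\|xQ\|^2$ for all $x\in\A(K)$ and all large $L$.
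\end{lemma}

\begin{proof}
The function $\log Z_\lambda$ is convex, and it is bounded below for $\beta\le1$. So Theorems~\ref{th:dom} and \ref{th:energy} give
\[
E_\lambda(\beta)\le\tfrac2\beta\big(\log Z_\lambda(\beta/2)-\log Z_\lambda(\beta)\big)=O(\beta^{-2}).
\]
Thus \eqref{eq:density} stays bounded as $L\to\infty$. Apply Proposition~\ref{prop:local} and rescale $Q$.
\end{proof}

Fix an ultrafilter $\cU$ on $(0,\infty)$ converging to $\infty$, and put $\varphi_\lambda=\lim_\cU\varphi_{\lambda,L}$. This is a translation invariant positive functional on $\fA$. It depends only on the class of $\lambda$, it is additive in $\lambda$, and $\varphi_0$ is a state. The next lemma describes the effect of fusion.

\begin{lemma}\label{lem:transfer}
Let $\sigma$ be localized in a bounded interval $K$. There are unitaries $u_t\in\fA$, $|t|\le1$, with the following property. Let $(x_n),(y_n)$ be bounded sequences in $\fA$, each term localized in an interval disjoint from $K$. If
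\[
\delta_n:=\sup_{|t|\le1}|\varphi_\lambda(x_nu_t)-\varphi_\nu(y_nu_t)|\to0,
\]
then $\varphi_{\lambda\sigma}(x_n)-\varphi_{\nu\sigma}(y_n)\to0$.
\end{lemma}

\begin{proof}
Take $k\in C_c^\infty(\R)$ equal to $1$ near $\overline K+[-1,1]$, and a bounded interval $K_1$ containing its support. Put $V_t=e^{it\Theta(k)}$ and $u_t=\sigma(V_t)V_t^*\in\A(K_1)$.

Let $x$ be localized in an interval disjoint from $K$, and let $L$ be large. Choose $\gamma$ as above, for an interval containing $K_1$ and the localization of $x$. By (F1), $\sigma_L=\Ad U(\gamma)\circ\sigma\circ\Ad U(\gamma)^*$ is equivalent to $\sigma$. The product $\lambda'=\lambda\circ\sigma_L$ acts on $\H_\lambda$, and $\lambda'\circ\iota_L=\lambda\circ\iota_L\circ\sigma$ on the algebra of that interval. Put $H=\beta L_0^\lambda$ and $H'=\beta L_0^{\lambda'}$. For $|t|\le1$, the rotation by $\beta t$ is the time $t$ flow of $\beta k_L\partial_\theta$ times a diffeomorphism supported away from $\gamma K$. So (F1) gives
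\[
e^{itH'}e^{-itH}=\lambda(\iota_Lu_t).
\]
On the strip $0\le\operatorname{Im}z\le1$ consider
\[
F_{\lambda,x,L}(z)=\frac{\tr\big(\lambda(\iota_Lx)\,e^{izH'}e^{-(1+iz)H}\big)}{Z_0(\beta)} .
\]
It is continuous, and analytic in the interior. By H\"older's inequality and Theorem~\ref{th:dom}, it is bounded by $d(\lambda)d(\sigma)\|x\|$. Since $\sigma(x)=x$,
\[
F_{\lambda,x,L}(t)=\varphi_{\lambda,L}(xu_t)\quad(|t|\le1),\qquad F_{\lambda,x,L}(i)=\varphi_{\lambda\sigma,L}(x).
\]

We need equicontinuity on both edges of the strip. On the lower edge, Lemma~\ref{lem:normal} gives
\[
|\varphi_{\lambda,L}(xu_t)-\varphi_{\lambda,L}(xu_s)|\le d(\lambda)^{1/2}\|x\|\,\|(u_t-u_s)Q\|,
\]
and $t\mapsto u_tQ$ is norm continuous. On the upper edge, put $\psi(y)=\tr(\lambda(\iota_Ly)e^{-H'})/Z_0(\beta)$ and $w_t=(u_t-1)(u_t-1)^*$. Then $F_{\lambda,x,L}(t+i)-F_{\lambda,x,L}(i)=\psi((u_t-1)x)$, whose squared modulus is at most $d(\lambda\sigma)\|x\|^2\psi(w_t)$. With $\Phi$ the left inverse of $\sigma$ on $\A(K_1)$, (F3) and Lemma~\ref{lem:normal} give
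\[
\psi(w_t)\le d(\sigma)^2\psi(\sigma(\Phi w_t))=d(\sigma)^2\varphi_{\lambda\sigma,L}(\Phi w_t)\le d(\sigma)^2\|Q'^*\Phi(w_t)Q'\|
\]
for a compact $Q'$. As $\Phi$ is normal, the right side tends to $0$ with $t$. It depends on neither $x$ nor $L$.

Now put $F=F_{\lambda,x_n,L}-F_{\nu,y_n,L}$. It is bounded by a constant $C\ge1$ independent of $n$ and $L$. By the lower edge estimate, for each $n$ we have $|F|\le\delta_n+1/n$ on $[-1,1]$ for all $L$ in a set belonging to $\cU$. The two-constants theorem gives $|F(is)|\le C(\delta_n+1/n)^{m(s)}$ for $0<s<1$, where $m(s)>0$ is the harmonic measure of $[-1,1]$. By the Poisson formula and the upper edge estimate, $|F(is)-F(i)|\le\eta(s)$, where $\eta$ is independent of $n,L$ and $\eta(s)\to0$ as $s\to1$. Take the limit along $\cU$, then let $n\to\infty$, and finally let $s\to1$.
\end{proof}

The following amenability property of unitarily braided categories goes back to Longo and Roberts \cite{LR}. We include a short proof.

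\begin{lemma}\label{lem:amen}
If $\rho$ is irreducible and $d=d(\rho)$, then
\[
\liminf_{n\to\infty}\big(\dim\End(\rho^n)\big)^{1/n}\ge d^2.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the normalized categorical trace on $\End(\rho^n)$, and let $\varepsilon_1,\dots,\varepsilon_{n-1}$ be the braid generators. Let $\mathsf E$ be the $\tau$-preserving expectation onto $\End(\rho^{n-1})\otimes1$. Then $\mathsf E(\varepsilon_{n-1})$ is the statistics parameter, a scalar of modulus $1/d$ \cite{GL,LR}. Put $c_j=\varepsilon_j\cdots\varepsilon_{n-1}$ for $j<n$, and $c_n=1$. For $j<i$ the braid relations give
\[
c_i^*c_j=c_j\,\varepsilon_{n-2}^{-1}\cdots\varepsilon_{i-1}^{-1}=a\,\varepsilon_{n-1}a'
\]
with $a,a'$ unitaries in $\End(\rho^{n-1})\otimes1$. So $\|\mathsf E(c_i^*c_j)\|=1/d$ for $i\neq j$.

In $\End(\rho^n)\otimes\overline{\End(\rho^n)}$ put $X_n=\sum_jc_j\otimes\bar c_j$ and $Y_n=X_nY_{n-1}$, with $Y_1=1$. We have $\|(\mathsf E\otimes\bar{\mathsf E})(X_n^*X_n)\|\le n+n(n-1)d^{-2}$. By induction,
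\[
(\tau\otimes\bar\tau)(Y_n^*Y_n)\le n!\prod_{j=1}^n\big(1+(j-1)d^{-2}\big).
\]
Now $Y_n=\sum_bb\otimes\bar b$ for a family of $n!$ unitaries $b$. The left side equals $\tr G^2$, where $G=[\tau(b^*b')]$ is their Gram matrix. Hence
\[
\dim\End(\rho^n)\ge\operatorname{rank}G\ge\frac{(\tr G)^2}{\tr G^2}\ge\prod_{j=1}^n\frac j{1+(j-1)d^{-2}},
\]
and the factors tend to $d^2$.
\end{proof}

\begin{theorem}\label{th:KW}
For every conformal net and every finite-index representation $\rho$,
\[
\lim_{\beta\to0}Z_\rho(\beta)/Z_0(\beta)=d(\rho).
\]
\end{theorem}

\begin{proof}
We may assume that $\rho$ is irreducible. Since $\cU$ is arbitrary, it suffices to show that $\varphi_\rho(1)=d:=d(\rho)$.

Let $\cS$ be the countable set of irreducible sectors occurring in products of $\rho$ and $\bar\rho$. Put $\varphi=\sum_{\lambda\in\cS}c_\lambda\varphi_\lambda$, with $c_\lambda>0$ and $\sum c_\lambda d(\lambda)<\infty$. Let $(\varpi,\Xi)$ be its GNS representation, and let $W$ be the unitary implementing $\alpha_1$ and fixing $\Xi$. If $\lambda$ is a finite sum of elements of $\cS$, then $\varphi_\lambda$ is dominated by a multiple of $\varphi$. So $\varphi_\lambda=\langle\Xi,D_\lambda\varpi(\cdot)\Xi\rangle$ for a unique positive $D_\lambda\in\varpi(\fA)'$. It commutes with $W$ and is additive in $\lambda$.

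Let $\cZ$ consist of the elements of the centre of $\varpi(\fA)''$ that commute with $W$. By locality, the weak cluster points of $\frac1N\sum_{a=1}^N\varpi(\alpha_ax)$ lie in $\cZ$. By the mean ergodic theorem, $\cZ\Xi$ is therefore dense in $\ker(W-1)$, so $\cZ$ is maximal abelian on that subspace. Since $D_\lambda$ commutes with $\cZ$ and $\Xi$ separates $\varpi(\fA)'$, it follows that $D_\lambda\in\cZ$.

For self-adjoint $z\in\cZ$, Kaplansky's theorem gives a bounded self-adjoint sequence $x_n\in\fA$ with $\varpi(x_n)\Xi\to z\Xi$. Translating $x_n$ by an integer does not change $\|(\varpi(x_n)-z)\Xi\|$. So we may take $x_n$ localized away from any given bounded interval.

Let $\lambda,\sigma$ be finite sums of elements of $\cS$, with $\sigma$ localized in $K$. Choose such sequences $x_n$ for $zD_0$ and $y_n$ for $zD_\lambda$, away from $K$. Both $\varphi_\lambda(x_nu_t)$ and $\varphi_0(y_nu_t)$ converge to $\langle\Xi,zD_0D_\lambda\varpi(u_t)\Xi\rangle$, uniformly in $t$. Lemma~\ref{lem:transfer} gives $\langle\Xi,z(D_0D_{\lambda\sigma}-D_\lambda D_\sigma)\Xi\rangle=0$. As $z$ is arbitrary,
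\[
D_0D_{\lambda\sigma}=D_\lambda D_\sigma .
\]
Fusion is commutative, so the vacuum occurs in $(\rho\bar\rho)^n$ with multiplicity $\dim\End(\rho^n)$. Hence
\[
(D_\rho D_{\bar\rho})^n=D_0^{2n-1}D_{(\rho\bar\rho)^n}\ge\dim\End(\rho^n)\,D_0^{2n}.
\]
Taking $n$-th roots in the abelian algebra $\cZ$, Lemma~\ref{lem:amen} gives $D_\rho D_{\bar\rho}\ge d^2D_0^2$. Therefore $D_\rho+D_{\bar\rho}\ge2dD_0$, and $\varphi_\rho(1)+\varphi_{\bar\rho}(1)\ge2d$. Both terms are at most $d$ by Theorem~\ref{th:dom}, so both equal $d$.
\end{proof}

For a completely rational net, the global index $\mu$ is the sum of $d(\lambda)^2$ over the irreducible sectors \cite{KLM}. We use two further results about such nets.

\smallskip
\noindent(F5) \cite{CLTW}. There is exactly one locally normal KMS state for $\alpha$ at inverse temperature $1$. It is the geometric one, obtained by composing $\omega$ with the isomorphism induced by $x\mapsto e^{2\pi x}$.

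\smallskip
\noindent(F6) \cite{LX}. The flip orbifold $(\A\otimes\A)^{\Z_2}$ has a representation on $\H$ of index $4\mu$, hence of dimension $2\sqrt\mu$, whose conformal Hamiltonian is $L_0/2+c/16$.

\begin{theorem}\label{th:cardy}
If $\A$ is completely rational, then for every finite-index representation $\lambda$,
\[
Z_\lambda(\beta)\sim d(\lambda)\,\mu^{-1/2}\,e^{\pi^2c/6\beta},\qquad\beta\to0 .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{th:KW} it suffices to treat the vacuum. For $x,y\in\fA$, the KMS function of the Gibbs state of $\beta L_0$ for the pair $\iota_Lx,\iota_Ly$ is bounded by $\|x\|\|y\|$. For $t$ in a compact set and $L$ large, its boundary values are $\varphi_{0,L}(x\alpha_t(y))$ and $\varphi_{0,L}(\alpha_t(y)x)$. These are equicontinuous by Lemma~\ref{lem:normal}. By the Poisson formula, the KMS functions converge along $\cU$, locally uniformly on the closed strip. So $\varphi_0$ is a KMS state. It is locally normal by the same lemma, hence geometric by (F5).

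The Schwarzian derivative of $e^{2\pi x}$ is $-2\pi^2$, so $\varphi_0(\Theta(h))=\frac{\pi c}{12}\int h$. For $h\ge0$ the operator $\Theta(h)$ is bounded below. Truncating it from above shows that $\lim_\cU\varphi_{0,L}(\Theta(h))\ge\varphi_0(\Theta(h))$. By \eqref{eq:density} this means $\lim_\cU\beta^2E_0(\beta)\ge\pi^2c/6$. Together with Theorem~\ref{th:energy}, we get $\beta^2E_0(\beta)\to\pi^2c/6$. Thus
\[
v(\beta):=\log Z_0(\beta)+\tfrac12\log\mu-\frac{\pi^2c}{6\beta}
\]
satisfies $\beta v(\beta)\to0$.

The vacuum heat trace of the flip orbifold is $\frac12(Z_0(\beta)^2+Z_0(2\beta))\sim\frac12Z_0(\beta)^2$. Theorem~\ref{th:KW}, applied to the representation in (F6), gives $Z_0(\beta/2)/Z_0(\beta)^2\to\sqrt\mu$. In other words, $2v(\beta)-v(\beta/2)\to0$. Since $2^{-k}v(2^{-k}\beta)\to0$ as $k\to\infty$, we may telescope:
\[
v(\beta)=\sum_{k\ge0}2^{-k-1}\big(2v(2^{-k}\beta)-v(2^{-k-1}\beta)\big).
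\]
Hence $|v(\beta)|\le\sup_{s\le\beta}|2v(s)-v(s/2)|\to0$.
\end{proof}

\section{An index pairing and KK-theory for arbitrary conformal nets}\label{sec:JLO}

We use the conventions of \cite[Sect.~2]{CH} for spectral triples and entire cyclic cohomology of nonunital Banach algebras.

Let $\cS$ be a countable set of irreducible finite-index sectors which contains the vacuum $0$ and is closed under conjugation and under taking subsectors of products. Every irreducible finite-index sector belongs to such a set. If $\A$ is completely rational, we may take all sectors. Choose localized representatives $\rho_i$, $i\in\cS$, acting on spaces $\H_i$. Let $\mathcal R_\cS$ be the fusion ring, with basis $[\rho_i]$ and fusion rules $\mathcal N_{ij}^k$.

Let $\fK$ be the $c_0$-direct sum of the algebras $K(\H_i)$, with coordinate representations $\pi_i$. For the set of all sectors of a completely rational net, this is the compact universal C*-algebra of \cite{CCHW}. Let $p_i\in K(\H_i)$ be a rank one projection onto a lowest energy vector.

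Fix $\kappa>0$, and put $\Lambda_i=(L_0^{\rho_i}+\kappa)^{1/2}$ and $\Lambda=\bigoplus_i\Lambda_i$. Let $\fK^1$ consist of those $x\in\fK$ for which $\Lambda x$ and $\Lambda x^*$ are everywhere defined and lie in $\fK$. We give it the norm $\|x\|+\|\Lambda x\|+\|\Lambda x^*\|$. Changing $\kappa$ perturbs $\Lambda$ by a bounded operator, so $\fK^1$ does not depend on $\kappa$.

\begin{proposition}\label{prop:alg}
$\fK^1$ is a Banach $*$-algebra with an approximate identity of projections, and it contains every $p_i$. It is dense in $\fK$ and closed under holomorphic functional calculus. Hence $K_0(\fK^1)=K_0(\fK)=\bigoplus_i\Z[p_i]$.
\end{proposition}

\begin{proof}
Completeness holds because $\Lambda$ is closed, and submultiplicativity because $\Lambda(xy)=(\Lambda x)y$. By Theorem~\ref{th:dom} there are finite rank projections $e_n\in\fK$ which commute with $\Lambda$ and increase to $1$. They form an approximate identity of $\fK$. They also form one of $\fK^1$, since $\Lambda e_nx=e_n\Lambda x$. We have $e_n\fK e_n\subset\fK^1$, which gives density, and clearly $p_i\in\fK^1$.

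Finally, let $x\in\fK^1$ and $(1+x)^{-1}=1+y$ with $y\in\fK$. Then $y=-x(1+y)$ and $y^*=-x^*(1+y^*)$, so $y\in\fK^1$. The statement on $K_0$ follows \cite{Bla}.
\end{proof}

On $\hat\H_i=\H_i\oplus\H_i$, graded by $1\oplus-1$, define
\begin{equation}\label{eq:triple}
\hat\pi_i(x)=\begin{pmatrix}\pi_i(x)&0\\0&0\end{pmatrix},\qquad
D_i=\begin{pmatrix}0&\Lambda_i\\\Lambda_i&0\end{pmatrix}.
\end{equation}
Thus $D_i$ is an odd square root of the shifted conformal Hamiltonian. The use of degenerate representations is taken from \cite{CH}. The Fredholm module $(\hat\H_i,\hat\pi_i,\operatorname{sgn}D_i)$ defines a class $\varepsilon_i\in K^0(\fK)$, namely that of the homomorphism $\pi_i:\fK\to K(\H_i)$.

Next we let the sectors act on $\fK$, following \cite{CCHW}. The product $\rho_j\circ\rho_i$ acts on $\H_j$ and contains $\rho_k$ with multiplicity $\mathcal N_{ji}^k$. This decomposition defines a representation of $\fK$ by compact operators on $\H_j$. For fixed $i,k$, only finitely many $\mathcal N_{ji}^k=\mathcal N_{\bar\imath k}^j$ are nonzero. So these representations are the coordinates of an endomorphism $\hat\rho_i$ of $\fK$.

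We can now state the main theorem.

\begin{theorem}\label{th:main}
Let $\A$ be any conformal net and let $\cS$ be as above.
\begin{itemize}
\item[(i)] Each $(\fK^1,(\hat\pi_i,\hat\H_i),D_i)$ is an even $\theta$-summable spectral triple. Its JLO cocycle $\tau_i$ satisfies
\[
\tau_i(p_j)=[p_j]\times\varepsilon_i=\delta_{ij}.
\]
In particular, the classes $[\tau_i]$ separate the sectors.
\item[(ii)] The assignments $[\rho_i]\mapsto[p_i],\ \{\hat\rho_i\},\ \varepsilon_i$ define, respectively, a group isomorphism $\phi_{-1}:\mathcal R_\cS\to K_0(\fK)$, an injective ring homomorphism $\phi_0:\mathcal R_\cS\to KK(\fK,\fK)$, and an injective group homomorphism $\phi_1:\mathcal R_\cS\to K^0(\fK)$. The last is onto if and only if $\cS$ is finite. For $x,y\in\mathcal R_\cS$,
\[
\phi_{-1}(y)\times\phi_0(x)=\phi_{-1}(\bar xy),\qquad\phi_0(x)\times\phi_1(y)=\phi_1(xy).
\]
In particular $[p_k]\times\{\hat\rho_i\}\times\varepsilon_j=\mathcal N_{ij}^k$.
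\item[(iii)] We have $\tr e^{-tD_i^2}=O(e^{\pi^2c/6t})$ as $t\to0$, and
\[
\sup_{t>0}\frac{\tr e^{-tD_i^2}}{\tr e^{-tD_0^2}}=\lim_{t\to0}\frac{\tr e^{-tD_i^2}}{\tr e^{-tD_0^2}}=d(\rho_i).
\]
If $\A$ is completely rational, then $\tr e^{-tD_i^2}\sim2d(\rho_i)\mu^{-1/2}e^{\pi^2c/6t}$.
\end{itemize}
\end{theorem}

\begin{proof}
We have $\tr e^{-tD_i^2}=2e^{-t\kappa}Z_{\rho_i}(t)$. So $\theta$-summability and (iii) follow from Theorems~\ref{th:dom}, \ref{th:energy}, \ref{th:KW} and \ref{th:cardy}.

For $x\in\fK^1$, the commutator $[D_i,\hat\pi_i(x)]$ is off-diagonal with entries $\pi_i(\Lambda x)$ and $-\pi_i(\Lambda x^*)^*$. Hence $\hat\pi_i$ maps $\fK^1$ continuously into the domain of the derivation induced by $D_i$. By the index formula \cite[Thm.~2.4]{CH} and Proposition~\ref{prop:alg}, $\tau_i$ is an entire cyclic cocycle and $\tau_i(p_j)$ is the index of the compression of $D_i$ by $\hat\pi_i(p_j)$. This projection is zero for $i\ne j$, and it is even of rank one for $i=j$. So $\tau_i(p_j)=\delta_{ij}$, which is also the rank of $\pi_i(p_j)$. This proves (i).

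The algebra $\fK$ is a separable AF algebra with free $K_0$-group. The universal coefficient theorem \cite{Bla} gives $K^0(\fK)=\prod_{\cS}\Z$ and $KK(\fK,\fK)=\End K_0(\fK)$. By (i), the $\varepsilon_i$ are the coordinate vectors, which gives the claims about $\phi_{\pm1}$. By construction,
\[
[p_k]\times\{\hat\rho_i\}=\sum_j\mathcal N_{\bar\imath k}^j[p_j],\qquad\{\hat\rho_i\}\times\varepsilon_j=\sum_k\mathcal N_{ij}^k\varepsilon_k .
\]
These are the two identities in (ii). The first shows that $\phi_0(x)$ acts on $K_0(\fK)\simeq\mathcal R_\cS$ as multiplication by $\bar x$. Since $\mathcal R_\cS$ is commutative and unital, $\phi_0$ is an injective ring homomorphism.
\end{proof}

\begin{remark}
For a completely rational net, the maps $\phi_{-1}$ and $\phi_0$ are those of \cite{CCHW,CCH}, and the proof of (ii) follows those papers and \cite{CH}. The new points are the unconditional existence of the $\theta$-summable triples and part (iii). The index pairing identifies the sector and the heat trace gives its dimension. In the completely rational case, the heat traces also determine $c$ and $\mu$.
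\end{remark}

\section{Superconformal tensor products and CFT models}\label{sec:models}

\subsection{Conformal nets with and without superconformal tensor product}

A superconformal tensor product for $\A$ \cite[Def.~5.1]{CH} consists of a graded-local net $\B$ such that $\A\otimes\B$ is superconformal, together with a graded Ramond representation of $\B$ satisfying the trace-class condition. Let $h_\B$ be the lowest energy of this representation, and let $e_\B$ be an even rank one projection onto a lowest energy vector. The triples of \cite{CH} use the representation $\pi_i(\cdot)\otimes e_\B$ and the supercharge $G_0$. It is arranged there that $\kappa:=h_\B-(c+c_\B)/24>0$.

\begin{proposition}
Each of these triples is unitarily equivalent to the direct sum of \eqref{eq:triple}, for this $\kappa$, and a triple with zero representation. In particular it has the same differentiable algebra $\fK^1$ and the same JLO cocycle.
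\end{proposition}

\begin{proof}
Let $\mathcal K_+$ be the range of $1\otimes e_\B$. It is even and it reduces $G_0^2$, which restricts to $L_0^{\rho_i}+\kappa$ on it. Put $\mathcal K_-=(\operatorname{sgn}G_0)\mathcal K_+$, an odd subspace. Then $\mathcal K_+\oplus\mathcal K_-$ reduces $G_0$. Identifying $\mathcal K_-$ with $\mathcal K_+$ by $\operatorname{sgn}G_0$ gives \eqref{eq:triple}. The representation vanishes on the orthogonal complement, which therefore contributes neither to the derivation nor to the reduced JLO cochain.
\end{proof}

So the differentiable algebra does not depend on the superconformal tensor product, a point left open in \cite[Rem.~5.8]{CH}. On the other hand, many nets have no such product.

\begin{proposition}\label{prop:nogo}
A nontrivial conformal net with $\ker(L_0-1)=\{0\}$ admits no superconformal tensor product.
\end{proposition}

\begin{proof}
Suppose that $\A\otimes\B$ is superconformal. Its vacuum space then carries a representation of the Neveu--Schwarz algebra, with odd generators $G_s$ and with $L_n=L_n^\A\otimes1+1\otimes L_n^\B$. For $f$ real and supported in an interval $K$, the field $G(f)$ is self-adjoint and affiliated with $\A(K)\bar\otimes\B(K)$, see \cite[Sect.~2]{CHL}. Write $\hat\Omega=\Omega\otimes\Omega_\B$ and $\mathcal K=\Omega\otimes\H_\B$.

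The vector $G_{-3/2}\hat\Omega$ has energy $3/2$. The energies of $\A$ are integers and $1$ does not occur, so this vector lies in $\mathcal K$. Applying powers of $L_{-1}$, we get $G(f)\hat\Omega\in\mathcal K$. For a smooth vector $\zeta\perp\mathcal K$ and $b\in\B(K)'$,
\[
\langle G(f)\zeta,(1\otimes b)\hat\Omega\rangle=\langle\zeta,(1\otimes b)G(f)\hat\Omega\rangle=0 .
\]
The vectors $(1\otimes b)\hat\Omega$ are dense in $\mathcal K$, so $G(f)\zeta\perp\mathcal K$. The projection onto $\mathcal K$ commutes with $L_0$ and $G(f)$ is symmetric. Hence $G(f)$ also preserves the smooth vectors of $\mathcal K$. By a partition of unity, so does every $G_s$.

It follows that $2L_{-2}\hat\Omega=G_{-1/2}G_{-3/2}\hat\Omega\in\mathcal K$. But the component of $L_{-2}\hat\Omega$ orthogonal to $\mathcal K$ is $L_{-2}^\A\Omega\otimes\Omega_\B$, of squared norm $c/2>0$. This is a contradiction.
\end{proof}

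\subsection{Applications to chiral CFT models}

\begin{example}
For loop group nets, Assumption~3.3 of \cite{CH} now follows from \cite{Ten,Gui2}. So $\mathcal R_\cS$ is the Verlinde ring when $\cS$ consists of all sectors, and Theorem~\ref{th:main} recovers the main theorems of \cite{CH}.
\end{example}

\begin{example}
The Virasoro nets and the moonshine net have no vectors of energy $1$. By Proposition~\ref{prop:nogo} they have no superconformal tensor product, contrary to what is stated in \cite[Sect.~5.2]{CH}. The argument there invokes the Kazama--Suzuki construction. That construction makes the coset of $\A_{G_\ell}\otimes\mathcal F^{\dim G-\dim H}$ by the diagonal $H$-currents superconformal, where $\mathcal F$ is the free Fermi net. This coset is in general not the tensor product of the ordinary coset with the fermions. The K-theoretic conclusions of \cite{CH} for these models nevertheless hold, by Theorem~\ref{th:main}.
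\end{example}

\begin{example}
Let $\A=\B^G$, where $G$ is an infinite compact group of automorphisms of a conformal net $\B$. The irreducible representations of $G$ label a set $\cS$ of sectors of $\A$, with the same fusion rules and dimensions. It is infinite, so $\A$ is not completely rational and lies outside the scope of \cite{CH}. Theorem~\ref{th:main} applies to it. For $\B=\A_{\mathrm{SU}(2)_1}$ and $G=\mathrm{SO}(3)$ one obtains the Virasoro net with $c=1$. With $q=e^{-\beta}$, the sector of spin $j$ has
\[
\frac{Z_j(\beta)}{Z_0(\beta)}=q^{j^2}\,\frac{1-q^{2j+1}}{1-q},
\]
which is at most $2j+1$ and tends to $2j+1$, as \eqref{eq:intro1} requires.
\end{example}

Two questions remain open. The first is whether irreducible sectors of infinite index satisfy the trace-class condition; the Pimsner--Popa inequality behind Theorem~\ref{th:dom} is not available for them. The second is whether the characters of every completely rational net are modular. Theorem~\ref{th:cardy} establishes the leading asymptotics that modularity predicts.

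\end{document}
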